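\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Wp}{W_{\sqrt{p}Q}}
\newcommand{\Vp}{V_{\sqrt{p}Q}}
\newcommand{\Wak}{\mathbb{W}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\vac}{|0\rangle}
\newcommand{\FF}{\mathrm{FF}}
\DeclareMathOperator{\Com}{Com}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
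\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ev}{ev}

\title[Logarithmic level-rank duality]{Logarithmic level-rank duality for higher rank triplet $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Creutzig, Dimofte, Garner and Geer conjectured that the higher rank triplet $W$-algebra $\Wp$ of type $A_{n-1}$ and an affine coset $\N$ built from the $S$-duality kernel algebra are mutual commutants in $np$ pairs of free fermions. We prove this for all $n,p\geq2$, extend it to every simply-laced type, and show that $\N$ is simple and self-dual. For $n=2$ we also prove that $\N$ is $C_2$-cofinite and that the two module categories are braid-reversed equivalent.
\end{abstract}
\maketitle

\section{Introduction}
Level-rank duality realizes the simple affine vertex algebra $L_p(\mathfrak{sl}_n)$ as one of two mutual commutants in the algebra $\FF(np)=V_{\Z^{np}}$ of $np$ pairs of free fermions. Creutzig, Dimofte, Garner and Geer \cite[Sections 1.1 and 6.4]{CDGG} conjectured a {\it logarithmic level-rank duality}. In it, $L_p(\mathfrak{sl}_n)$ is replaced by the {\it higher rank triplet $W$-algebra} $\Wp$ of \cite{FT}, and the partner is an affine coset of the $S$-duality kernel algebra tensored with free fermions. The two algebras live on different boundaries of one three-dimensional field theory, and their module categories should be braid-reversed equivalent. The evidence in \cite{CDGG} consists of an identity between deformable families of cosets and of branching computations for $n=2$. We prove the commutant statement in every rank, and the equivalence of categories for $n=2$.

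Let $\g$ be a simply-laced simple Lie algebra with root lattice $Q$, weight lattice $P$ and Coxeter number $h$. Let $G$ be its simply-connected group, and fix an integer $p\geq2$. The algebra $\Wp$ is the joint kernel of the narrow screening operators on the lattice algebra $\Vp$ (see \cite{S1}). We choose two more data.
\begin{enumerate}
\item A positive definite integral lattice $\Lambda\supseteq Q$ with $\Lambda\cap\mathbb{Q}Q=Q$. Then $V_\Lambda=\bigoplus_{\lambda\in P/Q}V_{Q+\lambda}\otimes Z_\lambda$, where $Z_0=V_{\Lambda\cap Q^\perp}$ and each $Z_\lambda$ is zero or a simple $Z_0$-module.
\item A simple vertex operator superalgebra $E=\bigoplus_{\Delta\in\frac12\Z_{\geq0}}E_\Delta$ with $E_0=\C\vac$ and $L_1E_1=0$, and an embedding $L_{p-1}(\g)\subseteq E$ with $\g\subseteq E_1$.
\end{enumerate}
The {\it free fermion case} is $\g=\mathfrak{sl}_n$, $\Lambda=\Z^n$, $E=\FF(n(p-1))$.

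The {\it kernel algebra} is the simple vertex operator superalgebra
\begin{align}\label{kernel}
\A\simeq\bigoplus_{\lambda\in P_+}L(\lambda)\otimes\hat V(\lambda)\otimes Z_\lambda .
\end{align}
Here $G$ acts by automorphisms through its simple modules $L(\lambda)$, and $\hat V(\lambda)$ is the Weyl module of level $1-h$. This is the large level limit of the $S$-duality kernel of \cite{CG} (see also \cite{Mo,CDS}). We construct it over the flag variety in Section \ref{sect:kernel}, as was done for $\mathfrak{sl}_2$ in \cite{CNS}. The diagonal action of $\hat\g$ on $\A\otimes E$ has level $p-h$, and we set
\begin{align}
\N=(\A\otimes E)^{\g[t]},\qquad F=V_\Lambda\otimes E.
\end{align}

\begin{thm}\label{mthm1}
For all $\g$, $p$, $\Lambda$ and $E$ as above, $\Wp$ and $\N$ embed in $F$ as the commutants of each other. In the free fermion case they are mutual commutants in $\FF(np)$.
\end{thm}

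In \cite{CDGG} the coset is adjusted by a simple current extension and a $\Z_n$-orbifold. In our formulation the abelian charges are fixed by the choice of $\Lambda$, and no further adjustment is needed.

Theorem \ref{mthm1} rests on a geometric realization of $\N$. Let $\Omega_0\subseteq F$ be the commutant of the diagonal Cartan currents. It carries an action of the negative Borel subgroup $B$ (Section \ref{sect:setting}). For a $B$-module $X$, write $H^j(X)=H^j(G/B,G\times_BX)$.

\begin{thm}\label{mthm2}
We have $\N\simeq H^0(\Omega_0)$ as vertex operator superalgebras, and $H^j(\Omega_0)=0$ for $j>0$. Moreover, $\N$ is self-dual and simple.
\end{thm}

Let $\N^+\subseteq\N$ be the subalgebra of even vectors of integral conformal weight.

\begin{thm}\label{mthm3}
Consider the free fermion case with $p\geq n-1$. If $\Wp$ and $\N^+$ are $C_2$-cofinite, then the categories of grading-restricted generalized supermodules over $\Wp$ and over $\N$ are braid-reversed equivalent. For $n=2$ the hypothesis holds for every $p\geq2$, and $\N$ is $C_2$-cofinite.
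\end{thm}

We do not prove $C_2$-cofiniteness for $n\geq3$, so in that range the categorical half of the conjecture remains conditional. We also do not discuss the explicit branching rules proposed in \cite{CDGG}.

The proofs run as follows. Adding the principal nilpotent current of $E$ to the conformal vector of $\Vp\subseteq F$ gives a Virasoro vector $\omega_W$. An estimate of conformal weights shows that its double commutant is $\Wp$. For the commutant itself we construct embeddings
\begin{align}\label{chain}
\N\hookrightarrow\Com(\omega_W)\hookrightarrow H^0(\Omega_0).
\end{align}
The main step is to prove, with $\ell=\dim G/B$, the $\N$-module isomorphisms
\begin{align}\label{key}
H^0(\Omega_0)^\ast\simeq H^{\ell}(\Omega_0^\ast(-2\rho))\simeq\N .
\end{align}
The first is Serre duality and the second is of Borel--Weil--Bott type. They force both maps in \eqref{chain} to be onto, and they then say that $\N$ is self-dual.

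Combining these two kinds of isomorphism, and passing from self-duality to simplicity, is Sugimoto's method for $\Wp$ \cite{S2} (see also \cite{LS}). We use it with a different fiber in order to bound a commutant from above, and we derive the second isomorphism from Wakimoto modules instead of Felder complexes. The vector $\omega_W$ and the automorphism of Lemma \ref{gauge} are free field versions of the Urod construction \cite{BFL,ACF}. Lemma \ref{deform} is a chiral analogue of Zamolodchikov's argument on conserved currents \cite{Z}, and its use of eigenvectors resembles \cite[Section 2]{ACF}. The dimension count for Theorem \ref{mthm3} follows the semisimple case \cite{DNO}.

\section{Preliminaries}
\subsection{Commutants and Serre duality}\label{sect:conv}
Vertex operator superalgebras are $\frac12\Z$-graded, and we assume no relation between weight and parity. We write $\partial$ for the translation operator. The restricted dual $X^\ast$ of a module is defined by means of $e^{zL_1}e^{\pi iL_0}z^{-2L_0}$ and the sign rule.

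If a vector $v$ of a module satisfies $L_{-1}v=0$, then $a_{(n)}v=0$ for all $a$ and all $n\geq0$, and $a\mapsto a_{(-1)}v$ is a module homomorphism \cite{Li}. Suppose that a conformal vector is the sum of commuting Virasoro vectors $\omega'$ and $\omega''$. It follows that $\Com(\omega')=\ker L'_{-1}$ and $\Com(\omega'')=\ker L''_{-1}$ are the commutants of each other.

For a vector $s$ in a $V$-module $X$, the {\it screening operator} $S_s\colon V\to X$ is the residue of the intertwining operator attached to $s$. By skew-symmetry,
\begin{align}\label{screening}
S_sv=-\sum_{j\geq0}\frac{(-L_{-1})^j}{j!}v_{(j)}s .
\end{align}
It commutes with the modes of every vector in its kernel, and it equals $s_{(0)}$ when $X=V$. By definition, $\Wp\subseteq\Vp$ is the joint kernel of the $S_s$ with $s=|-\alpha_i/\sqrt p\rangle$.

Let $T\subseteq B$ be the maximal torus and $\n$ the positive nilradical of $\g$. Let $\alpha_i$ be the simple roots, $e_i,f_i$ the Chevalley generators, $\rho$ the Weyl vector and $w_0$ the longest element of the Weyl group. We identify $\h$ with $\h^\ast$ so that $|\alpha_i|^2=2$, and put $\hgt\mu=(\mu,\rho)$. We write $\mu\leq\mu'$ if $\mu'-\mu\in Q_+=\sum_i\Z_{\geq0}\alpha_i$.

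All $B$-modules are rational, and $X(\mu)=X\otimes\C_\mu$. For $G$-modules $X,X'$ we have $H^0(X)=X$ and $\Ext^j_B(X,X')=\Ext^j_G(X,X')$ \cite[II.4.7]{J}.

\begin{thm}[{\cite[Section 2.1]{S2}}]\label{serre}
Let $B$ act on a vertex operator superalgebra $V$ by automorphisms fixing the conformal vector. Then $H^0(V)$ is a vertex operator superalgebra, and Serre duality gives $H^0(V)$-module isomorphisms $H^{\ell-j}(V^\ast(-2\rho))\simeq H^j(V)^\ast$.
\end{thm}

In \cite{S2} the algebra is purely even. The proof uses only the naturality of Serre duality with respect to the modes of global sections, so it covers superalgebras too.

\subsection{Our setting}\label{sect:setting}
Put $m=p-1$. For $x\in\g$, let $x^\Lambda\in V_Q=L_1(\g)$ and $x^E\in E$ be the corresponding currents. For $u\in\h$ set
\[
H(u)=u^\Lambda+u^E,\qquad J(u)=u^E-m\,u^\Lambda .
\]
These two families of currents commute. Let $\pi^\kappa_\mu$ denote the Fock module of level $\kappa$ and weight $\mu$. Under the currents $H(u)$,
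\[
F=\bigoplus_{\mu\in P}F_\mu,\qquad F_\mu=\pi^p_\mu\otimes\Omega_\mu,
\]
where $\Omega_\mu$ is the space of highest weight vectors of weight $\mu$.

For $r\geq1$, the Cartan currents and the extremal vectors of $L_r(\g)$ generate a copy of $V_{\sqrt rQ}$ \cite{DL}. For the diagonal $L_p(\g)$ this gives $\Vp\subseteq F$. This subalgebra commutes with $\Omega_0$, and $|\sqrt p\gamma\rangle$ is the product of the extremal vectors of weights $\gamma$ in $V_Q$ and $m\gamma$ in $L_m(\g)$.

Let $\omega_\Lambda$ and $\omega_E$ be the conformal vectors of $V_\Lambda$ and $E$, and let $\{u_a\}$ be an orthonormal basis of $\h$. Define
\begin{align*}
\omega_F&=\omega_\Lambda+\omega_E+\partial\rho^E,&
\omega_\pi&=\frac1{2p}\sum_aH(u_a)_{(-1)}H(u_a)+\frac mp\partial H(\rho),\\
\omega_\Omega&=\omega_F-\omega_\pi,&
\omega_W&=\omega_\pi+f,\qquad f=\sum_if_i^E .
\end{align*}
Their modes are written $L^F_n$, $L_n^\pi$, $L^\Omega_n$ and $L^W_n$.

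The eigenspaces of $L_0^F$ are finite-dimensional, and its eigenvalues are bounded below. Indeed, $E$ has finitely many isotypic components over $V_{\sqrt mQ}$, and $\partial\rho^E$ changes conformal weights by a linear function on a positive definite lattice.

The vector $\omega_\Omega$ is the usual coset conformal vector plus $\frac1p\partial J(\rho)$, so it is a conformal vector of $\Omega_0$. The vector $\omega_\pi$ is the conformal vector of $\Wp\subseteq\Vp$. The lowest eigenvalue of $L_0^\pi$ on $\pi^p_\mu$ is
\begin{align}\label{fockweight}
\frac{|\mu|^2}{2p}-\frac mp\hgt\mu .
\end{align}
Hence $f_i^E$ is primary of weight one for both $\omega_\pi$ and $\omega_\Omega$.

Let $V(\n)$ be the affine vertex algebra of $\n$ at level zero.

\begin{lemm}\label{serrerel}
The zero modes of the vectors $t_i=e_i\otimes f_i^\Lambda$ satisfy the Serre relations on every $V(\n)\otimes V_Q$-module.
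\end{lemm}
\begin{proof}
If $(\alpha_i,\alpha_j)=0$, then $t_i$ and $t_j$ commute. Let $(\alpha_i,\alpha_j)=-1$ and $\beta=2\alpha_i+\alpha_j$. Grade $V(\n)$ as usual and $V_Q$ by $L_0+\rho^\Lambda_{(0)}$. Then $t_{i(0)}^2t_j$ has degree one and lies in $V(\n)_\beta\otimes\pi^1_{-\beta}$. The first factor starts in degree two, since $\beta$ is not a root. The second starts in degree $\frac12|\beta|^2-\hgt\beta=0$. Thus $t_{i(0)}^2t_j=0$.
\end{proof}

Let $\chi$ be the character of $\n$ with $\chi(e_i)=-p$. Set
\[
x_i=f_i^\Lambda\otimes e_i^E\in\Omega_0,\qquad y_i=f_i^\Lambda\otimes\vac\in\Omega_{-\alpha_i},\qquad s_i=x_i-py_i .
\]
These vectors are primary of weight one for $\omega_F$. We let $T$ act through the zero modes of the $u^\Lambda$. Both $x\mapsto x^E$ and $x\mapsto x^E+\chi(x)\vac$ define homomorphisms $V(\n)\to E$. By Lemma \ref{serrerel} we obtain
\begin{itemize}
\item a $B$-action on each $\Omega_\mu$, with $f_i$ acting as $x_{i(0)}$;
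\item a $B$-action on $F$, with $f_i$ acting as $s_{i(0)}$.
\end{itemize}
They are rational because they preserve the eigenspaces of $L_0^F$. They fix $\omega_\Omega$ and $\omega_F$, respectively.

\begin{lemm}\label{Gaction}
The $B$-action on $F$ extends to $G$. The vector $\omega_\pi+\sum_ic_if_i^E$ is $B$-invariant if and only if all $c_i=1$. In particular, $\ker L^W_{-1}$ is a $G$-submodule of $F$.
\end{lemm}
\begin{proof}
Filter an eigenspace of $L_0^F$ by the eigenvalues of $\rho^E_{(0)}$. On the associated graded space $f_i$ acts as $-pf^\Lambda_{i(0)}$, and this action extends to $G$. Since $\Ext^1_B$ vanishes between $G$-modules, the first claim follows.

Put $z_i=f_i^\Lambda\otimes\alpha_i^E$. We have $L_n^\pi x_i=0$ for $n\geq-1$, and
\[
L^\pi_{-1}y_i=\tfrac1p(\partial y_i-z_i),\quad L_0^\pi y_i=y_i,\quad f^E_{j(0)}x_i=-\delta_{ij}z_i,\quad f^E_{j(1)}x_i=\delta_{ij}my_i .
\]
By \eqref{screening}, $s_{i(0)}\omega_\pi=-(z_i+m\partial y_i)$ and $s_{i(0)}f_j^E=\delta_{ij}(z_i+m\partial y_i)$. This gives the second claim. So $L^W_{-1}$ is a $B$-endomorphism of $F$, and hence a $G$-endomorphism.
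\end{proof}

\begin{lemm}\label{dualfiber}
We have $\Omega_0^\ast(-2\rho)\simeq\Omega_{-2\rho}$ as $\Omega_0$-modules and $B$-modules.
\end{lemm}
\begin{proof}
Let $w\in L_m(\g)$ be the extremal vector of weight $2m\rho$. Then $L_0^Fw=0$. Let $K\subseteq E$ be the commutant of the currents $u^E$. The subspace of $F$ with lattice momentum $0$ and $E$-weight $2m\rho$ is the tensor product of $K$ with the Fock space generated by $w$ under $\C\Lambda\oplus\h^E$. Its part of $L_0^F$-weight zero is $\C w$. Its part of weight one is spanned by the vectors $a_{(-1)}w$ with $a\in\C\Lambda\oplus\h^E\oplus K_1$. For each such $a$,
\[
L_1^Fa_{(-1)}w=a_{(0)}w-2\rho^E_{(1)}a_{(-1)}w=0 .
\]
So the functional $\xi\in F^\ast$ dual to $w$ is killed by $L^F_{-1}$. As $F$ is simple, $a\mapsto a_{(-1)}\xi$ is an isomorphism $F\simeq F^\ast$. It is $T$-equivariant, and it maps $F_{2m\rho}$ onto $F_0^\ast=(\pi_0^p)^\ast\otimes\Omega_0^\ast$. Hence $\Omega_{2m\rho}\simeq\Omega_0^\ast$.

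Since $2m\rho=-2\rho+2p\rho$, the leading mode of $|2\sqrt p\rho\rangle\in\Vp$ is an $\Omega_0$-module isomorphism $\Omega_{-2\rho}\to\Omega_{2m\rho}$. It raises $T$-weights by $2\rho$. Finally, $f_i$ acts by the zero mode of $x_i\in\Omega_0$, whose adjoint is $-x_{i(0)}$. So both isomorphisms commute with the $f_i$.
\end{proof}

\subsection{Deformation of a commuting pair}
Let $V=\bigoplus_{\mu\in P}V_\mu$ be a $P$-graded vertex operator superalgebra. Suppose that its conformal vector is the sum of commuting Virasoro vectors $\omega',\omega''\in V_0$ with $L'_0$ semisimple. Let $\phi=\sum_i\phi_i$, where $\phi_i\in V_{-\alpha_i}$ is even and primary of weight one for both $\omega'$ and $\omega''$. Suppose that $\phi(z)\phi(w)$ is regular. A {\it leading component} of a vector is a nonzero homogeneous component whose degree is maximal for $\leq$.

\begin{lemm}\label{deform}
The vectors $\omega'+\phi$ and $\omega''-\phi$ are commuting Virasoro vectors. Assume that $K=\ker L'_{-1}$ is contained in $V_0$.
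\begin{enumerate}
\item We have $\Com(\omega'+\phi)\subseteq V_{\leq0}$, and taking the component of degree zero is an injective homomorphism $\tau\colon\Com(\omega'+\phi)\to K$.
\item Assume also that the eigenvalues of $L'_0$ on $V_{-\beta}$ are $\geq1$ for simple roots $\beta$, and $>1$ for all other nonzero $\beta\in Q_+$. Then the image of $\tau$ is $\bigcap_i\ker S_{\phi_i}$. Here $V$ is viewed as a module over $(K,\omega'')$.
\end{enumerate}
\end{lemm}
\begin{proof}
By skew-symmetry and $\partial=L'_{-1}+L''_{-1}$,
\[
\omega'(z)\phi(w)\sim\frac{\phi(w)}{(z-w)^2}+\frac{(L'_{-1}\phi)(w)}{z-w}\sim\phi(z)\omega''(w),
\]
and likewise with $\omega'$ and $\omega''$ exchanged. The first assertion follows. Write $\tilde L_n=L'_n+\phi_{(n+1)}$.

(1) The modes of $\phi$ lower the degree. So each leading component of a vector in $\ker\tilde L_{-1}$ lies in $K$ and has degree zero. The projection $V_{\leq0}\to V_0$ is a homomorphism.

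(2) The operator $\tilde L_0$ preserves the finite-dimensional conformal weight spaces and is triangular with diagonal part $L'_0$. It is therefore invertible on $V_{<0}$. Hence each $v\in K$ has a unique lift $\tilde v\in v+V_{<0}$ with $\tilde L_0\tilde v=0$. The vector $v$ is in the image of $\tau$ exactly when $u=\tilde L_{-1}\tilde v$ vanishes.

We have $u\in V_{<0}$ and $\tilde L_0u=u$. The leading components of $u$ thus have $L'_0$-eigenvalue one, so their degrees are negative simple roots. Consequently $u=0$ if and only if all the components
\[
u_{-\alpha_i}=L'_{-1}\tilde v_{-\alpha_i}+\phi_{i(0)}v
\]
vanish. Now $L'_0u_{-\alpha_i}=u_{-\alpha_i}$, while the first summand involves only eigenvalues $\geq2$. So $u_{-\alpha_i}$ is the part of eigenvalue one of
\[
\phi_{i(0)}v=-\sum_{j\geq0}\frac{(-L'_{-1}-L''_{-1})^j}{j!}v_{(j)}\phi_i .
\]
Each $v_{(j)}\phi_i$ has eigenvalue one, because $v$ commutes with $\omega'$. Therefore $u_{-\alpha_i}=S_{\phi_i}v$.
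\end{proof}

\subsection{Wakimoto modules}
Let $N_+$ be the unipotent group of $\n$ and $\OO=\C[N_+[[t]]]$. Let $M$ be the $\beta\gamma$-system on $N_+$, with conformal vector $\omega_M$. We recall the following facts from \cite[Chapters 6 and 7]{Fr}.

The algebra $M$ is freely generated by coordinates $\gamma_\alpha\in\OO$ and currents $e_\alpha^L$, where $\alpha$ runs over the positive roots. The coordinate $\gamma_\alpha$ has conformal weight $0$ and $\h$-weight $-\alpha$. The operator products are given by the bracket of $\n$ and by its regular action on $\C[N_+]$. The other regular action gives a copy $V^R$ of $V(\n)$ commuting with the $x^L$. We normalize its currents $x^R$ so that the vector fields $x^R$ and $x^L$ are opposite at the identity. As a module over $\n[t]$, acting by the $x^L$,
\begin{align}\label{cofree}
M\simeq\OO\otimes V^R .
\end{align}

Let $b(u)$, $u\in\h$, be the generators of $\pi_0^\kappa$. There is an injective homomorphism $w_\kappa\colon V^{\kappa-h}(\g)\to M\otimes\pi_0^\kappa$ of the form
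\[
w_\kappa(e_i)=e_i^L,\quad w_\kappa(u)=u^M+b(u),\quad w_\kappa(f_i)=f_i^M+\kappa\,\partial\gamma_{\alpha_i}+\gamma_{\alpha_i}\otimes b(\alpha_i).
\]
Here $u^M,f_i^M\in M$ do not depend on $\kappa$ and are at most linear in the $e^L_\alpha$. The Sugawara vector is sent to
\begin{align}\label{sugawara}
\omega_M+\frac1{2\kappa}\sum_ab(u_a)_{(-1)}b(u_a)-\frac1\kappa\partial b(\rho).
\end{align}
The Wakimoto modules are $\Wak^\kappa_\mu=M\otimes\pi_\mu^\kappa$. For $\kappa=1$ and $b(u)=u^\Lambda$, the operators $S_i=(e_i^R\otimes f_i^\Lambda)_{(0)}$ commute with $\hat\g$.

Put $\uu=t\g[t]$. Lie algebra cohomology is computed with continuous cochains. For a smooth $\hat\g$-module $X$ with semisimple $\h$-action, let $\sH_\nu^j(X)$ be the subspace of $\h$-weight $\nu$ in $H^j(\n\oplus\uu,X)$. The next lemma is a variant of the usual comparison of Wakimoto and Verma modules.

\begin{lemm}\label{wakcoh}
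Let $\kappa>0$ and $\mu,\nu\in P$, with $\nu+\rho$ antidominant. Then $\sH^j_\nu(\Wak_\mu^\kappa)=0$ unless $j=0$ and $\mu=\nu$, in which case it is $\C|\nu\rangle$.
\end{lemm}
\begin{proof}
By \eqref{cofree}, the $\h$-weights of $H^\bullet(\n[t],\Wak^\kappa_\mu)$ lie in $\mu+Q_+$. The weights of the dual of $(\n\oplus\uu)/\n[t]$ lie in $Q_+$. Apply the Hochschild--Serre spectral sequence for the subalgebra $\n[t]$. It shows that a nonzero class requires $\nu=\mu+\beta$ with $\beta\in Q_+$.

Let the class have conformal depth $d\geq0$, counting $n$ for the cochain dual to $xt^n$. The corresponding weight space of the cohomology is an $\Ext$ group from a Verma module to $\Wak^\kappa_\mu$. So the two Casimir eigenvalues agree, that is, $|\nu+\rho|^2=|\mu+\rho|^2+2\kappa d$. Equivalently,
\[
|\beta|^2-2(\nu+\rho,\beta)+2\kappa d=0 .
\]
All three terms are nonnegative, so $\beta=0$ and $d=0$. In depth zero the complex computes $H^\bullet(\n,\C[N_+])=\C$.
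\end{proof}

\begin{lemm}\label{spectral}
Let $X$ be as above, with a commuting $B$-action. Let $\lambda\in P_+$ and $\nu=w_0(\lambda+\rho)-\rho$. Suppose that $\sH^j_\nu(X)=0$ for $j>0$, and that $\g\subseteq\hat\g$ acts locally finitely on every $H^i(X)$. Then there is a $G$-equivariant spectral sequence
\[
E_2^{j,i}=\Hom_\g\bigl(L(\lambda),H^j(\uu,H^i(X))\bigr)\Longrightarrow H^{i+j+\ell}(\sH_\nu^0(X)).
\]
It is natural for endomorphisms of the sheaf $G\times_BX$ that commute with $\hat\g$.
\end{lemm}
\begin{proof}
The cochains of weight $\nu$ form a complex of $B$-modules, and hence a complex of sheaves on $G/B$. Its hypercohomology is $H^\bullet(\sH^0_\nu(X))$. The other hypercohomology spectral sequence has second page $\sH^\bullet_\nu(H^i(X))$.

By Kostant's theorem, $\nu$ is a weight of $H^k(\n,L(\mu))$ only for $k=\ell$ and $\mu=\lambda$, and then with multiplicity one. The Hochschild--Serre sequence for the ideal $\uu$ therefore identifies $\sH_\nu^{j+\ell}(H^i(X))$ with $E_2^{j,i}$.
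\end{proof}

\subsection{The kernel algebra}\label{sect:kernel}
Let $V_P=\bigoplus_{\lambda\in P/Q}V_{Q+\lambda}$ and $X=M\otimes V_P=\bigoplus_{\mu\in P}\Wak^1_\mu$. The operators $S_i$ preserve the Sugawara grading, and each graded piece has finitely many $T$-weights. By Lemma \ref{serrerel}, $f_i\mapsto S_i$ defines a $B$-action on $X$, and likewise on $M\otimes V_\Lambda$. We define
\[
\A=H^0(M\otimes V_\Lambda),
\]
with conformal vector $\omega_M+\omega_\Lambda-\partial\rho^\Lambda$.

\begin{lemm}\label{integrable}
The subalgebra $\g\subseteq\hat\g$ acts locally finitely on every $H^j(X)$.
\end{lemm}
\begin{proof}
Fix $i$, and let $P_i\supseteq B$ be the corresponding minimal parabolic subgroup. For $\mu\in P$ with $a=(\mu,\alpha_i)+1\geq1$, consider
\[
S_i^a\colon\Wak^1_\mu\to\Wak^1_{\mu-a\alpha_i}.
\]
As $\hat\g$-modules, $H^0(P_i/B,P_i\times_BX)$ and $H^1(P_i/B,P_i\times_BX)$ are direct sums of copies of the kernels and of the cokernels of these maps, respectively.

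The fields $e_i^R$ and $\gamma=\gamma_{\alpha_i}$ generate a $\beta\gamma$-system $M_i$ of rank one. So $M=M_i\otimes M'$, and $S_i$ does not act on the factor $M'$. Write $M_i=\C[\gamma]\otimes M_i^\circ$, where $M_i^\circ$ is the polynomial ring in the creation modes of positive conformal weight. Then
\[
S_i=\pm\frac{d}{d\gamma}\,f^\Lambda_{i(-1)}+S',
\]
where $S'$ does not act on $\C[\gamma]$. The operators $e^\Lambda_{i(1)}$ and $f^\Lambda_{i(-1)}$ generate an $\mathfrak{sl}_2$ that acts locally finitely on $V_P$, and $\pi^1_\mu$ has weight $a$ for it. So $(f^\Lambda_{i(-1)})^a\colon\pi^1_\mu\to\pi^1_{\mu-a\alpha_i}$ is bijective.

On each conformal weight space of $M_i\otimes\pi^1_\mu$, the map $S_i^a$ is therefore a square matrix of polynomials in $d/d\gamma$ with invertible leading coefficient. Its determinant is nonzero, so it is onto and has finite-dimensional kernel. In particular $H^1(P_i/B,P_i\times_BX)=0$.

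It also follows that, in a fixed conformal weight, every $\h$-weight of $\ker S_i^a$ is obtained from a finite set by subtracting positive roots other than $\alpha_i$. Only finitely many such weights lie on a line $\nu+\Z\alpha_i$. Thus $f_i\in\hat\g$ acts locally nilpotently on $H^0(P_i/B,P_i\times_BX)$. By the Leray spectral sequence for $G/B\to G/P_i$, it does so on $H^j(X)$. The $e_i$ act locally nilpotently already on $X$.
\end{proof}

\begin{prop}\label{kernelprop}
We have $H^j(M\otimes V_\Lambda)=0$ for $j>0$. The algebra $\A$ is simple and decomposes as in \eqref{kernel}.
\end{prop}
\begin{proof}
For $\nu$ as in Lemma \ref{spectral}, Lemma \ref{wakcoh} gives $\sH_\nu^\bullet(X)=\C_\nu$ in degree zero. By Bott's theorem, the spectral sequence converges to $L(\lambda)$, placed in total degree $i+j=0$.

The term $E_2^{1,0}$ survives, so $H^1(\uu,H^0(X))=0$. Since conformal weights are bounded below, $H^0(X)$ is cofree over $\uu$. Indeed, it embeds in the cofree module on its invariants, and the cokernel has no invariants. Hence $E_2^{j,0}=0$ for $j>0$. If $i>0$ were minimal with $H^i(X)\neq0$, then $E_2^{0,i}$ would be nonzero for some $\lambda$ and would survive. This proves the vanishing.

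Write $H^0(X)=\bigoplus_\lambda L(\lambda)\otimes K_\lambda$, where $K_\lambda=\Hom_B(L(\lambda),X)\subseteq\Wak^1_\lambda$. The term $E_2^{0,0}$ shows that $K_\lambda^\uu\simeq L(\lambda)$. By its weights, the highest weight vector of $K_\lambda^\uu$ is $|\lambda\rangle$. So $K_\lambda$ has the character of $\hat V(\lambda)$, and each nonzero submodule contains $|\lambda\rangle$. As $w_1$ is injective, $K_0=V^{1-h}(\g)$, and this algebra is simple. We obtain
\[
\A=\bigoplus_{\lambda\in P_+}L(\lambda)\otimes K_\lambda\otimes Z_\lambda .
\]
Thus $\A$ is nonnegatively graded, $\A_0=\C\vac$, and $\A^G$ is simple.

Let $I$ be the largest proper ideal of $\A$; it is $G$-stable. Sending each $e_i^R$ to $1$ defines a homomorphism $(M\otimes V_\Lambda)^{\n[t]}=V^R\otimes V_\Lambda\to V_\Lambda$. It is $B$-equivariant for the standard $G$-action on $V_\Lambda$, so it induces a $G$-equivariant homomorphism $\A^{\n[t]}\to V_\Lambda$. The image is $G$-stable and contains $|\lambda\rangle\otimes Z_\lambda$ for all $\lambda\in P_+$. Taking $\lambda$ to be the highest root shows that it contains $V_Q$, so it is all of $V_\Lambda$.

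If $I\neq0$, then $I$ contains $L(\lambda)\otimes|\lambda\rangle\otimes z$ for some $\lambda$ and some $z\neq0$. The image of $I^{\n[t]}$ is then a nonzero ideal of $V_\Lambda$ and contains $\vac$. Hence $I^G\neq0$, which contradicts the simplicity of $\A^G$. So $\A$ is simple.

By quantum Galois theory (\cite{DLM}, \cite[Theorem 3.2]{McR1}), the multiplicity spaces of a compact automorphism group of a simple algebra are simple over the fixed points. We apply this to a compact form of $G$ together with the parity. It shows that $K_\lambda$ is simple whenever $Z_\lambda\neq0$. Comparing characters gives $K_\lambda\simeq\hat V(\lambda)$.
\end{proof}

\begin{rmk}
The decomposition \eqref{kernel} determines $\A$, so the choice of construction does not matter. Let $\bar G$ be the quotient of $G$ that acts faithfully. By \cite{CY,McR1}, a simple $G$-equivariant algebra structure on the right-hand side, extending that of $\A^G$, is the image of $\C[\bar G]$ under a fully faithful symmetric tensor functor on $\Rep\bar G$. The values of this functor on objects are prescribed. Two such functors differ by an automorphism of $\bar G$ that fixes every simple module, hence by an inner one. We shall not use this remark.
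\end{rmk}

\section{Proofs of Theorems \ref{mthm1}, \ref{mthm2} and \ref{mthm3}}
\subsection{Proof of \eqref{key}}
Let $Y=(M\otimes V_\Lambda)\otimes E=M\otimes F$, with $B$ acting through the operators $S_i$ and trivially on $E$. It has the diagonal currents $x^Y=w_1(x)+x^E$ and the conformal vector
\[
\omega_Y=\omega_M+\omega_\Lambda-\partial\rho^\Lambda+\omega_E .
\]
Put $R=Y^{\g[t]}$, so that $\N=H^0(R)$. The conformal vector $\omega_\N$ of $R$ and $\N$ is $\omega_Y$ minus the Sugawara vector of the $x^Y$. We regard $w_p$ as a map into $Y$ by taking $b(u)=H(u)$.

\begin{lemm}\label{gauge}
There is an automorphism $\Phi$ of $Y$ that fixes $\omega_Y$ and every vector of $V_\Lambda$, such that
\begin{align*}
\Phi(e_i^Y)&=w_p(e_i),&\Phi(u^Y)&=w_p(u),\\
\Phi(f_i^Y)&=w_p(f_i)+f_i^E,&\Phi(e_i^R)&=e_i^R+e_i^E .
\end{align*}
\end{lemm}
\begin{proof}
The fields $\gamma_\alpha,e_\alpha^Y$ have the same operator products as $\gamma_\alpha,e^L_\alpha$. They define an embedding $\iota\colon M\to Y$. The annihilation modes of the $\beta\gamma$-system $\iota(M)$ act locally nilpotently on $Y$. So $Y=\iota(M)\otimes F'$, where
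\[
F'=\Com(\iota(M))=(\OO\otimes F)^{\n[t]} .
\]
The $\n[t]$-action on $E$ integrates to $N_+[[t]]$. Hence evaluation at the identity is a vertex superalgebra isomorphism $\ev\colon F'\to F$. Let $\Psi=\iota\otimes\ev^{-1}$ and $\Phi=\Psi^{-1}$. Then $\Phi$ fixes $V_\Lambda$, and $\Phi(e_i^Y)=e_i^L$.

To prove $\Phi(a)=a'+c$ with $c\in F$, it suffices to show that $a-\Psi(a')$ is an $\n[t]$-invariant element of $\OO\otimes F$ with value $c$ at the identity. We do so for the pairs
\[
(a,a')=(e_i^R,e_i^R),\quad(u^M+u^E,u^M),\quad(\omega_M+\omega_E,\omega_M),\quad(f_i^Y,w_p(f_i)).
\]

Each of $e_i^R,u^M,\omega_M,f_i^M$ has the form $v=\varphi+\sum_\alpha\varphi_{\alpha(-1)}e^L_\alpha$ with $\varphi,\varphi_\alpha\in\OO$. For such a vector, $\iota(v)-v=\sum_\alpha\varphi_\alpha\otimes e_\alpha^E$. For $v=e_i^R$ its value at the identity is $-e_i^E$. For the other three vectors each $\varphi_\alpha$ has nonzero $\h$-weight, so the value is zero. Hence the four differences lie in $\OO\otimes F$ and have the values $e_i^E$, $u^E$, $\omega_E$ and $f_i^E$.

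Invariance means that $e^Y_{j(n)}a=\Psi(e^L_{j(n)}a')$ for all $j$ and all $n\geq0$. For the first pair both sides vanish. For the second and third they are the same multiple of $e_j^Y$. The second pair then gives $\Psi(w_p(u))=u^Y$. So for the fourth pair both sides are the same combination of $\alpha_i^Y$ and $\vac$, because the two families of currents have the same level.
\end{proof}

From now on we transport all structures on $Y$ by $\Phi$, and we give $M\otimes F_\mu$ the degree $\mu$. The currents act by $w_p$ plus terms that lower the degree. The generator $f_i$ of the Lie algebra of $B$ acts by
\begin{align}\label{newB}
(x_i+e_i^R\otimes y_i)_{(0)},
\end{align}
and here too the second term lowers the degree. So the filtration of $Y$ by $\hgt\mu$ is stable under $\hat\g$ and $B$. It is finite in each conformal weight, and
\begin{align}\label{grY}
\operatorname{gr}Y=\bigoplus_{\mu\in P}\Wak^p_\mu\otimes\Omega_\mu,
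\end{align}
where $\hat\g$ acts on the first factor and $B$ on the second.

\begin{lemm}\label{sigma}
We have $R\subseteq Y_{\leq0}$. Taking the component of degree zero is an injective $B$-equivariant homomorphism $\sigma\colon R\to\Omega_0$, and $\sigma(\omega_\N)=\omega_\Omega$.
\end{lemm}
\begin{proof}
A leading component of a vector in $R$ lies in $(\Wak_\mu^p)^{\g[t]}\otimes\Omega_\mu$. Vectors of $(\Wak_\mu^p)^{\g[t]}$ are killed by the Sugawara operator $L_{-1}$. By Section \ref{sect:conv} they are then killed by all nonnegative modes of $M\otimes\pi_0^p$. So this space is zero for $\mu\neq0$, and is $\C\vac$ for $\mu=0$. This proves the first two claims. The last follows on subtracting \eqref{sugawara}, with $\kappa=p$, from $\omega_Y$.
\end{proof}

\begin{prop}\label{bwb}
We have $H^j(\Omega_{-2\rho})=0$ for $j\neq\ell$, and $H^\ell(\Omega_{-2\rho})\simeq\N$ as $\N$-modules. Here $\N$ acts on the left-hand side through $H^0(\sigma)$.
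\end{prop}
\begin{proof}
By \eqref{grY} and Lemma \ref{wakcoh}, $\sH^j_{-2\rho}(Y)$ vanishes for $j>0$ and is isomorphic to $\Omega_{-2\rho}$ for $j=0$. This isomorphism is $B$-linear. It is also $R$-linear, since the modes of $R$ preserve the filtration and act on $\operatorname{gr}Y$ through $\sigma$.

By Proposition \ref{kernelprop}, $H^i(Y)$ vanishes for $i>0$ and is $\A\otimes E$ for $i=0$. Lemma \ref{spectral} with $\lambda=0$ now gives $\N$-module isomorphisms
\begin{align}\label{derived}
H^{j+\ell}(\Omega_{-2\rho})\simeq H^j(\uu,\A\otimes E)^\g\qquad(j\in\Z).
\end{align}
The right-hand side is zero for $j<0$ and is $\N$ for $j=0$. The left-hand side is zero for $j>0$.
\end{proof}

Theorem \ref{serre}, Lemma \ref{dualfiber} and Proposition \ref{bwb} prove \eqref{key}. They also give $H^j(\Omega_0)=0$ for $j>0$.

\begin{rmk}
By \eqref{derived}, the higher derived $G[[t]]$-invariants of $\A\otimes E$ vanish. This is the assumption under which \cite[Section 6.4]{CDGG} identifies the boundary algebra with a coset.
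\end{rmk}

\subsection{Proof of Theorem \ref{mthm2}}\label{sect:proof2}
Let $C=\Com(\omega_W)\subseteq F$. We apply Lemma \ref{deform}(1) to $F=\bigoplus_\mu F_\mu$, with $\omega'=\omega_\pi$ and $\phi=f$. Since $\ker L^\pi_{-1}=\Omega_0$, we get an injective homomorphism $\tau\colon C\to\Omega_0$. It is $B$-equivariant because $y_{i(0)}$ lowers the degree.

The character $\chi$ defines a vertex algebra homomorphism $V^R\to\C$, and hence a homomorphism
\[
\hat\chi\colon Y^{\n[t]}=V^R\otimes F\to F .
\]
It sends $x_i+e_i^R\otimes y_i$ to $s_i$. By \eqref{newB} it is $B$-equivariant.

\begin{lemm}\label{chi}
We have $\hat\chi(\omega_\N)=\omega_F-\omega_W$ and $\hat\chi(R)\subseteq C$. Moreover, $\tau\circ\hat\chi=\sigma$ on $R$.
\end{lemm}
\begin{proof}
A vector of $R$ has total $\h$-weight zero, so its component of degree $-\beta$ lies in $V^R_\beta\otimes F_{-\beta}$. By Lemma \ref{gauge}, the Sugawara vector lies in $M\otimes\pi^1_0\otimes L_m(\g)$, and $\omega_Y$ has degree zero. For $\beta\neq0$, the component of $\omega_\N$ is therefore a vector of conformal weight two in $V_\beta^R\otimes\pi_0^1\otimes L_m(\g)_{-\beta}$. It vanishes unless $\beta$ is a root, and then it is a multiple of $e_\beta^R\otimes f_\beta^E$. Hence
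\[
\hat\chi(\omega_\N)=\omega_\Omega-\sum_ic_if_i^E
\]
for some constants $c_i$. This vector is $B$-invariant, so Lemma \ref{Gaction} gives $c_i=1$.

For $a\in R$ we now have $L^W_{-1}\hat\chi(a)=\hat\chi(\partial a-\omega_{\N(0)}a)=0$. The last claim holds because $\hat\chi$ preserves degrees and is the identity on $\Omega_0$.
\end{proof}

By Lemma \ref{Gaction}, $C$ is a $G$-module, so $H^0(C)=C$. Applying $H^0$ to the injections $R\to C\to\Omega_0$ gives the embeddings \eqref{chain}. They preserve the conformal vectors. By \eqref{key}, the weight spaces of $\N$ and $H^0(\Omega_0)$ have the same finite dimensions. Therefore
\begin{align}\label{NisC}
\N\simeq\Com(\omega_W)\simeq H^0(\Omega_0),
\end{align}
and \eqref{key} becomes $\N^\ast\simeq\N$.

By \eqref{kernel}, $\N_0=\C\vac$. Let $I\neq0$ be an ideal of $\N$, viewed as a submodule of $\N^\ast$. Its annihilator is a proper ideal of $\N$, so it does not contain $\vac$. Thus $I$ has a nonzero vector of weight zero, and $I=\N$. This proves Theorem \ref{mthm2}. \qed

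\subsection{Proof of Theorem \ref{mthm1}}
By \eqref{NisC} and Section \ref{sect:conv}, it remains to identify
\[
U=\Com(\omega_\Omega-f)=\ker(\partial-L^W_{-1})
\]
with $\Wp$. We now grade $F$ by the zero modes of the currents $J(u)$. Then $f_i^E$ has degree $-\alpha_i$, and $\Vp$ has degree zero. We shall apply Lemma \ref{deform} with $\omega'=\omega_\Omega$, $\omega''=\omega_\pi$ and $\phi=-f$. Put $F^\circ=V_Q\otimes L_m(\g)$.

\begin{lemm}\label{reduction}
We have $\ker L^\Omega_{-1}=\Vp$ and $U\subseteq F^\circ$.
\end{lemm}
\begin{proof}
A vector in $\ker L^\Omega_{-1}$ commutes with $\Omega_0$. In particular it commutes with the $J(u)$, and with the currents of $V_\Lambda$ orthogonal to $\h$. So its lattice momenta lie in $\Lambda\cap\h=Q$, and its $H$-weights lie in $pQ$. It thus belongs to $\bigoplus_{\mu\in pQ}F_\mu=\Vp\otimes\Omega_0$. On this space $L^\Omega_{-1}=1\otimes\partial$, whose kernel is $\Vp$.

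The invariant form of $F$ for the conformal vector $\omega_\Lambda+\omega_E$ is nondegenerate on the simple subalgebra $F^\circ$. So $F=F^\circ\oplus(F^\circ)^\perp$. Both summands are stable under $\partial$ and under the modes of $F^\circ$, so $U$ decomposes accordingly. A leading component of a vector in $U\cap(F^\circ)^\perp$ would lie in $\Vp\cap(F^\circ)^\perp=0$.
\end{proof}

We may therefore assume that $\Lambda=Q$ and $E=L_m(\g)$.

\begin{lemm}\label{gap}
For $0\neq\beta\in Q_+$, the eigenvalues of $L_0^\Omega$ in degree $-\beta$ are at least $1+(\hgt\beta-1)/p$.
\end{lemm}
\begin{proof}
The algebra $\Vp$ commutes with $\omega_\Omega$ and preserves degrees. Over it, the subspace of degree $-\beta$ is generated by vectors of $\Omega_{-\beta}$ with lattice momentum $0$ and $E$-weight $-\beta$. Let $d\geq1$ be the least conformal weight at which $-\beta$ occurs in $L_m(\g)$. On these generators $L_0^F\geq d+\hgt\beta$. By \eqref{fockweight},
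\[
L_0^\Omega\geq d-\frac{|\beta|^2}{2p}+\frac{\hgt\beta}p .
\]
So it suffices to prove that $|\beta|^2\leq2+2p(d-1)$.

Unitarity of $L_m(\g)$ gives $|\beta|^2\leq2md$, which settles the case $d\geq m$. Since $\beta$ is a sum of at most $d$ roots, we also have $|\beta|^2\leq2d^2=2+2(d+1)(d-1)$. This settles the case $d\leq m$.
\end{proof}

By Lemmas \ref{reduction} and \ref{gap}, Lemma \ref{deform}(2) applies. It identifies $U$ with the joint kernel of the operators $S_{f_i^E}$ on $\Vp$, and it sends $\omega_W$ to $\omega_\pi$. The vector $f_i^E\in\Omega_{-\alpha_i}$ generates the simple $\Vp$-module $V_{\sqrt pQ-\alpha_i/\sqrt p}$, in which it is the vector $|-\alpha_i/\sqrt p\rangle$. So these operators are the narrow screening operators, and $U\simeq\Wp$. \qed

\subsection{Proof of Theorem \ref{mthm3}}
We use three known results.
\begin{itemize}
\item For $\g=\mathfrak{sl}_2$, the algebra $\Wp$ is $C_2$-cofinite \cite{AM}.
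\item Let $m,p\geq2$ be coprime and $|g|^2=2mp$. The joint kernel $W_{m,p}$ of the screening operators of momenta $g/p$ and $-g/m$ on $V_{\Z g}$ is $C_2$-cofinite \cite{TW}.
\item Over a $C_2$-cofinite vertex operator algebra of CFT type, every grading-restricted module has finite length and is $C_2$-cofinite \cite{Hu,ABD}. So its conformal extensions are $C_2$-cofinite.
\end{itemize}

\begin{prop}\label{c2}
Let $\N_p$ be the algebra $\N$ for $\g=\mathfrak{sl}_2$, $\Lambda=Q$ and $E=V_Q^{\otimes(p-1)}$. Then $\N_2\simeq W_{\sqrt2Q}$, and $\N_p$ is a conformal extension of $\N_{p-1}\otimes W_{p-1,p}$ for $p\geq3$. In particular, $\N_p$ is $C_2$-cofinite.
\end{prop}
\begin{proof}
Write $F=F'\otimes V_Q$ with $F'=V_Q^{\otimes m}$, and let $\se,\sh,\sff$ be the currents of the last factor. Let $a\in F'$ be the diagonal current of the simple root $\alpha$, so that $a_{(1)}a=2m$. The subalgebra $V_{\sqrt mQ}\subseteq F'$ has the conformal vector
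\[
\omega_m=\tfrac1{4m}a^2+\tfrac{m-1}{2m}\partial a,\qquad a^2=a_{(-1)}a .
\]

{\it Step 1.} Consider $V=V_{\sqrt mQ}\otimes V_Q$ with conformal vector $\omega_m+\omega_Q+\frac12\partial\sh$, graded by its weights under $H(\alpha)=a+\sh$. Here $\ker L^\pi_{-1}=V_{\Z g}$, where $g=(\sqrt m\alpha,-m\alpha)$ and $|g|^2=2mp$. The momentum of $\sff$ projects to $g/p$. By \eqref{fockweight}, Lemma \ref{deform}(2) applies with $\omega'=\omega_\pi$ and $\phi=\sff$. So $\tau$ identifies the commutant $C'$ of $\omega_\pi+\sff$ in $V$ with the kernel of the screening operator of momentum $g/p$ on $V_{\Z g}$.

For $p=2$ we have $V=F$, and we obtain $\N_2\simeq W_{\sqrt2Q}$. From now on let $p\geq3$.

{\it Step 2.} The derivation $D=(a\otimes\se)_{(0)}$ preserves conformal weights and raises $\sh$-weights. So $\Theta=\exp(-D/2p)$ is an automorphism of $F$ and of $V$. It also acts on the $V$-module $V'=V_{\sqrt mQ-\alpha/\sqrt m}\otimes V_Q$. We have
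\[
Da=2m\,\partial\se,\qquad D\se=0,\qquad D\sh=-2a\otimes\se,\qquad D\sff=a\otimes\sh+\partial a .
\]
At level one, $\se_{(-1)}\se=\se_{(-2)}\se=0$ and $\sh_{(-1)}\se=-\se_{(-1)}\sh=\partial\se$. It follows that $D^3$ kills $\omega_\pi$ and $\sff$, and that modulo $\vac\otimes V_Q$,
\begin{align*}
\omega_\pi&\equiv\tfrac1{4p}a^2+\tfrac1{2p}a\otimes\sh+\tfrac m{2p}\partial a,&D^2\omega_\pi&\equiv0,\\
D\omega_\pi&\equiv-\tfrac1p\bigl(a^2+(m-1)\partial a\bigr)\otimes\se,&D^2\sff&\equiv-2a^2\otimes\se .
\end{align*}
Summing the exponential series, we find $\zeta\in V_Q$ with
\begin{align}\label{theta1}
\Theta(\omega_\pi+\sff)=\tfrac mp\,\omega_m\otimes\bigl(\vac+\tfrac1p\se\bigr)+\vac\otimes\zeta .
\end{align}
If a vector $y$ of the first factor satisfies $a_{(n)}y=-2\delta_{n,0}y$ for $n\geq0$, then
\begin{align}\label{theta2}
\Theta^{\pm1}(y\otimes\vac)=y\otimes\bigl(\vac\pm\tfrac1p\se\bigr).
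\end{align}

{\it Step 3.} Let $X$ be the commutant of the vector \eqref{theta1} in $W_{\sqrt mQ}\otimes V_Q$. We claim that $X\simeq W_{m,p}$. Take $y=|-\alpha/\sqrt m\rangle$ and $s=y\otimes(\vac-\frac1p\se)\in V'$. By \eqref{screening} and \eqref{theta2},
\[
\Theta^{-1}(W_{\sqrt mQ}\otimes V_Q)=\ker S_s,\qquad\Theta^{-1}X=C'\cap\ker S_s .
\]
By \eqref{theta1}, $\omega_\pi+\sff$ lies in $\ker S_s$, so its modes commute with $S_s$. Thus for $v\in C'$ the vector $S_sv$ is killed by $L^\pi_{-1}+\sff_{(0)}$. As in Lemma \ref{deform}(1), it vanishes if and only if its component of degree zero does. That component is $-\frac1pS_{y\otimes\se}\tau(v)$, and $y\otimes\se$ has momentum $-g/m$. Together with Step 1 this proves the claim.

{\it Step 4.} In $F$ we have $\omega_W=\omega_\pi+\sff+f'$, where $f'\in F'$ is the vector $f$ for the parameter $p-1$. By \eqref{theta1} and \eqref{theta2},
\[
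\Theta\omega_W=\tfrac mp\bigl(\omega_m+\tfrac pmf'\bigr)\otimes\bigl(\vac+\tfrac1p\se\bigr)+\vac\otimes\zeta .
\]
The automorphisms $\exp(c\,a_{(0)})$ of $F'$ rescale $f'$ and fix $\omega_m$ and $\omega_{F'}$. So the proof of Theorem \ref{mthm1} gives mutual commutants $W'\simeq W_{\sqrt mQ}$ and $\N'\simeq\N_{p-1}$ in $F'$, where $W'$ has conformal vector $\omega_m+\frac pmf'$.

The vector $\Theta\omega_W$ lies in $W'\otimes V_Q$, and its commutant there is isomorphic to $X$. Hence $\Theta(\N_p)=\Com(\Theta\omega_W)$ contains $\N'\otimes X$. By \eqref{screening}, $\Theta\omega_F\in\omega_F+\C\partial^2\se$. So the conformal vector $\Theta(\omega_F-\omega_W)$ is the sum of $\omega_{\N'}$ and a vector of $X$. This proves the statement on $\N_p$, and $C_2$-cofiniteness follows by induction.
\end{proof}

The algebra $\FF(2p)$ is a conformal extension of $V_Q^{\otimes p}\otimes V_{\sqrt2\Z}^{\otimes p}$. So in the free fermion case with $n=2$, both $\N^+$ and $\N$ are conformal extensions of $\N_p\otimes V_{\sqrt2\Z}^{\otimes p}$. This proves the last assertion of Theorem \ref{mthm3}.

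For the first assertion we need the following results.
\begin{enumerate}
\item[(a)] The grading-restricted generalized modules over a simple, self-dual, $\Z_{\geq0}$-graded, $C_2$-cofinite vertex operator algebra form a modular tensor category. In particular it is finite and rigid \cite[Theorem 1.3]{McR3}. Tensor products of such algebras correspond to Deligne products \cite{McR2}.
\item[(b)] A conformal superalgebra extension is a commutative algebra in the category of supermodules, and its supermodules are the local modules \cite{CKM}.
\item[(c)] A simple commutative algebra $A$ in a finite braided tensor category $\mathcal B$ is exact \cite{CST}. Its categories $\mathcal B_A$ of modules and $\mathcal B_A^{\mathrm{loc}}$ of local modules are then finite tensor categories, and $(\FP\mathcal B_A)^2\leq\FP\mathcal B\cdot\FP\mathcal B_A^{\mathrm{loc}}$ \cite{SY}.
\item[(d)] If $\mathcal C\to\mathcal E$ is a fully faithful tensor functor between finite tensor categories, then $\FP\mathcal C\leq\FP\mathcal E$, with equality only for an equivalence \cite[Section 6.3]{EGNO}.
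\end{enumerate}

For $p\geq n-1$, the algebra $\Wp$ is simple and self-dual \cite{S2}. The invariant form of $\N$ restricts nondegenerately to $\N^+$. So $\N^+$ is self-dual, and it is simple by the argument of Section \ref{sect:proof2}.

Let $\mathcal C=\Rep(\Wp)\boxtimes\mathrm{sVec}$ and $\mathcal D$ be the categories of supermodules over $\Wp$ and $\N$. By (a), (b) and (c) they are finite braided tensor categories. The algebra $F=\FF(np)$, with conformal vector $\omega_F$, is a simple commutative algebra in $\mathcal B=\Rep(\Wp)\boxtimes\mathcal D$. Every $\FF(np)$-module is a sum of copies of $F$ and its parity shift, so $\mathcal B_F^{\mathrm{loc}}=\mathrm{sVec}$. By (c),
\begin{align}\label{fp}
(\FP\mathcal B_F)^2\leq\FP\mathcal C\cdot\FP\mathcal D .
\end{align}

Consider the induction functors $\mathcal C\to\mathcal B_F\leftarrow\mathcal D$. By Theorem \ref{mthm1}, a morphism to $F$ from an object of $\mathcal C$ or of $\mathcal D$ has its image in the unit object $\Wp\otimes\N$. So for $X,X'$ both in $\mathcal C$ or both in $\mathcal D$, rigidity gives
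\[
\Hom_{\mathcal B_F}(X\otimes F,X'\otimes F)=\Hom_{\mathcal B}(X'^\ast\otimes X,F)=\Hom_{\mathcal B}(X,X').
\]
Both functors are thus fully faithful. By (d) and \eqref{fp}, both are equivalences.

The braiding of $\mathcal B$ gives each induced module a half-braiding in $\mathcal B_F$. The double braiding of an object of $\mathcal C$ with an object of $\mathcal D$ is trivial. So the two braidings that $\mathcal B_F$ receives from $\mathcal C$ and from $\mathcal D$ are reverse to each other, and $\mathcal D\simeq\mathcal C^{\mathrm{rev}}$. \qed

\end{document}
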